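\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,hmargin={2.5cm,2.5cm},vmargin={3cm,3cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mm}{\mathfrak{m}}
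\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Sharp lifespan and blow up of small solutions of the positive energy NV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the lifespan of solutions of the Novikov-Veselov (NV) equation at positive energy $E$. This equation is known to be locally well-posed in $H^s(\R^2)$ for $s>-1$. For every such $s$ we prove that the shortest lifespan among data of size $\ve$ is exactly of order $\ve^{-4}|\ln\ve|^3$. In particular, arbitrarily small smooth data may blow up in finite time, and the shortest lifespan on a fixed ball of $L^2$ is of order $E^{1/2}(\ln E)^3$ as $E\to+\infty$. The lower bound combines bilinear estimates on long time intervals with a reduction of the strongest resonant interactions to linear Schr\"odinger systems. The upper bound is given by explicit solutions built from three Gaussian beams.
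\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}
We consider real-valued solutions $v=v(t,x,y)$ of the Novikov-Veselov (NV) equation at a fixed energy $E>0$,
\be\label{NV}
\begin{aligned}
&\pd_t v=8(\pd_z^3+\pd_{\bar z}^3)v+2\pd_z(vw)+2\pd_{\bar z}(v\bar w)-2E(\pd_z w+\pd_{\bar z}\bar w),\\
&\pd_{\bar z}w=-3\pd_z v,\qquad v|_{t=0}=v_0,
\end{aligned}
\ee
where $z=x+iy$ and $w$ is obtained from $v$ by the bounded Fourier multiplier $-3\pd_{\bar z}^{-1}\pd_z$.

The main theorem of Kazeykina and Mu\~noz \cite[Theorem 1.1]{KM2} has two parts: \eqref{NV} is locally well-posed in $H^s(\R^2)$ for $s>\frac12$, and the lifespan is bounded below by a multiple of $E^\al$, for an unspecified $\al>0$. Chapouto, Correia and Ramos \cite[Theorem 1.1]{CCR} have extended the first part to the whole subcritical range. They show that for $s>-1$ the smooth solutions exist for a time depending only on $E$ and $\|v_0\|_{H^s}$, and that on this time interval their flow extends to an analytic map from $H^s$ to $C_tH^s$. We denote by $T^*(v_0)$ the maximal forward time of existence of the resulting solution.

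Here we give the optimal form of the second part, in the same range of $s$. We use the norm
\[
\|f\|_{H^s_E}:=\|(E-\Delta)^{s/2}f\|_{L^2},
\]
which is equivalent to the usual one and respects the scaling of \eqref{NV}.

\begin{thm}\label{Main}
Let $s>-1$. There are constants $c,C,\ve_0>0$, depending only on $s$, such that the following holds for all $E>0$ and $0<\ve\le\ve_0$. Put
\[
T_{E,\ve}:=E^{-3/2}\,\ve^{-4}\,|\ln\ve|^3 .
\]
\begin{enumerate}
\item If $v_0$ is real and $\|v_0\|_{H^s_E}\le\ve E^{(1+s)/2}$, then $T^*(v_0)>c\,T_{E,\ve}$, and
\be\label{growth}
\|v(t)\|_{H^s_E}\le C\ve E^{(1+s)/2}\exp\big(C(\ve^4E^{3/2}t)^{1/3}\big),\qquad 0\le t\le c\,T_{E,\ve}.
\ee
\item There is a real $v_0\in H^\infty(\R^2)$ with $\|v_0\|_{H^s_E}\le\ve E^{(1+s)/2}$ and $T^*(v_0)\le C\,T_{E,\ve}$. The corresponding solution satisfies $\|v(t)\|_{H^{s'}}\to\infty$ as $t\uparrow T^*(v_0)$, for every $s'>-1$.
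\end{enumerate}
\end{thm}

Negative times are covered by the symmetry $(t,z)\mapsto(-t,-z)$. For $s=0$ the norm does not depend on $E$, and we obtain the following statement on high energies.

\begin{cor}\label{CorE}
If $A>0$ and $E/A^2$ is large enough, then
\[
\inf_{\|v_0\|_{L^2}\le A}T^*(v_0)\ \sim\ \frac{E^{1/2}}{A^4}\,\ln^3\Big(\frac{E}{A^2}\Big).
\]
If in addition $v_0\in H^s$ with $s>0$, the lower bound holds for the lifespan in $H^s$.
\end{cor}

Thus $\al=\frac12$ is admissible in \cite[Theorem 1.1]{KM2} for every $s\ge0$, and it is the best exponent for $s=0$. If $s>0$ and the data are measured in the $E$-independent norm of $H^s$, Theorem \ref{Main} places the best exponent in $[\frac12,\frac12+2s]$. We do not determine it in that normalization.

\subsection{The NV equation}
Equation \eqref{NV} goes back to Manakov \cite{Man} and to Novikov and Veselov \cite{NV}. It is integrable through the scattering problem for $-\Delta+v-E$. Local well-posedness for $s>\frac12$ was obtained by Angelopoulos \cite{A} for $E=0$, and in \cite{KM1,KM2} for $E<0$ and $E>0$. Adams and Gr\"unrock \cite{AG} reached $s>-\frac34$ for $E=0$ by observing that the symmetrized nonlinearity contains the resonance function as a factor. The range $s>-1$ in \cite{CCR} is obtained from this structure by an infinite normal form reduction, after a rescaling that makes $|E|$ small. Long times correspond to the opposite regime. There the energy creates a second family of resonances, on which the nonlinearity does not vanish.

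\subsection{Ideas of the proof}
Let $E=1$. Three interacting frequencies are the sides of a triangle, and the new resonances are the triangles with circumradius one. We compute the resonance function, the multiplier and the transversality of the group velocities exactly in terms of this triangle. This leads to a bilinear estimate on intervals of length $T$ with constant $T^{1/4+}$. We work with dyadic blocks as in Tao \cite{Tao}, in Bourgain spaces \cite{B} with modified weights. The weakening of the weight at high modulation and the auxiliary $L^2L^1$ norm follow Bejenaru and Tao \cite{BT} and Ginibre, Tsutsumi and Velo \cite{GTV}. Resonant blocks are treated by a nonlinear Loomis-Whitney inequality, an idea of Bejenaru, Herr, Holmer and Tataru \cite{BHHT}. We use the weighted version due to Duncan \cite{Du}, which rests on work of Zhang \cite{Z} and Zorin-Kranich \cite{ZK}.

The bilinear estimate alone stops short of $T=\ve^{-4}$. However, all interactions gain a power of $T$ except one: a free wave with frequency close to $0$ or to the circle $|\xi|=2$ acts on the rest of the solution. After a localization in phase space, this action is that of a potential in a one-dimensional Schr\"odinger system. A wave packet crosses the potential only once, so the potential that it sees has size $\ve$ in $L^2$ of space and time. This gives the growth rate $\exp(C(\ve^4t)^{1/3})$, which remains below a small power of $1/\ve$ up to time $c\,\ve^{-4}|\ln\ve|^3$.

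The solutions that blow up are obtained from the zero solution by a double Moutard transformation. Taimanov and Tsarev \cite{TT} used this transformation to produce blow up at $E=0$, and it was applied at positive energy in \cite{NTT} to construct embedded eigenvalues. Our contribution is the choice of the generating function, a sum of three Gaussian beams along the sides of a thin acute triangle, and the sharp estimate of the resulting datum. The mechanism is analogous to the explosive three-wave interaction \cite{KRB}.

\subsection{About the global well-posedness problem}
At nonzero energy, inverse scattering yields global solutions for data that are small in weighted norms \cite{Nov}, and the small localized data tested numerically by Kazeykina and Klein \cite{KK} are radiated away. At zero energy, Nachman, Perry and Tataru \cite{NPT} proved global well-posedness on the range of the Miura map. Theorem \ref{Main} shows that for $E>0$ no smallness condition in an unweighted Sobolev space $H^s$ ensures global existence, however large $s$ is.

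\subsection{Organization of this paper}
Section \ref{S2} describes the geometry of the resonances. Section \ref{S3} collects the convolution estimates used in Section \ref{S4}, where the bilinear estimates are proved. The two parts of Theorem \ref{Main} are proved in Sections \ref{S5} and \ref{S6}.

\medskip
{\bf Notations.} We identify $\R^2$ with $\Com$, denote the real scalar product by a dot, and put $\jb{\xi}=(1+|\xi|^2)^{1/2}$. The constants in $\lesssim$ and $\sim$ may depend on $s$. A bound by $T^{a+}$ means a bound by $C_{a'}T^{a'}$ for every $a'>a$. If $v$ solves \eqref{NV} at energy $1$, then $Ev(E^{3/2}t,E^{1/2}z)$ solves it at energy $E$, and the $H^s_E$ norm of the new datum is $E^{(1+s)/2}\|v_0\|_{H^s}$. Hence \emph{we assume from now on that $E=1$}.

\section{The resonance function}\label{S2}

\subsection{Frequency triangles}
After symmetrization as in \cite{AG}, equation \eqref{NV} reads
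\[
(\pd_t+ip(D))v=B(v,v),\qquad p(\xi)=2\re(\xi^3)\big(1-3|\xi|^{-2}\big),
\]
where $B$ is the bilinear Fourier multiplier with symbol $im(\xi_1,\xi_2)$,
\be\label{m}
m=3\re\Big[\xi_3\Big(\frac{\xi_1}{\bar\xi_1}+\frac{\xi_2}{\bar\xi_2}\Big)\Big],\qquad \xi_1+\xi_2+\xi_3=0 .
\ee
We call $\xi_1,\xi_2$ the inputs and $-\xi_3$ the output. The linear group is $U(t)=e^{-itp(D)}$, and the group velocity $V=\nabla p$ is given by
\be\label{V}
\overline{V(\xi)}=6\big(\xi^2-2\xi/\bar\xi+\bar\xi^2/\xi^2\big).
\ee
With $V_j=V(\xi_j)$, define
\[
\Omega=p(\xi_1)+p(\xi_2)+p(\xi_3),\qquad \cD=\det(V_1-V_3,V_2-V_3).
\]
Outside a null set, $\xi_1,\xi_2,\xi_3$ are the sides of a nondegenerate triangle. If $R$ is its circumradius, we can write
\[
\xi_1=R(\la_2-\la_3),\quad \xi_2=R(\la_3-\la_1),\quad \xi_3=R(\la_1-\la_2),\qquad |\la_j|=1 .
\]
Let $\al_j$ be the angle opposite to $\xi_j$, and put
\begin{gather*}
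k_j=|\cos\al_j|,\qquad \varpi=\cos\al_1\cos\al_2\cos\al_3,\qquad \Lambda=\la_1\la_2\la_3,\\
\Gamma=|\ima\Lambda|,\qquad h=R^2-1,\qquad g=|1-R^{-2}|.
\end{gather*}
In Sections \ref{S2}--\ref{S4}, $(j,l,n)$ is a permutation of $(1,2,3)$. We have $|\xi_j|=2R\sin\al_j$, $|\la_l+\la_n|=2k_j$, and
\be\label{edge}
4-|\xi_j|^2=4R^2k_j^2-4h .
\ee

\begin{lem}\label{Ident}
With an absolute constant $C>0$, one has
\begin{gather}
|\Omega|=6\Gamma g\,|\xi_1\xi_2\xi_3|,\qquad |m|=6\Gamma k_3|\xi_3|,\label{Om}\\
|V_l-V_n|\ge 12R^{-1}|\xi_j|\,(2R\Gamma k_j-|h|),\label{dV}\\
|\cD|=CR^{-3}|\xi_1\xi_2\xi_3|\,\big|\Gamma^2(4R^2\varpi+h)+h^2(1+\varpi)\big|.\label{D}
\end{gather}
\end{lem}

\begin{proof}
We have $\xi_j/\bar\xi_j=-\la_l\la_n$. Hence $\xi_1\xi_2\xi_3=\pm i\Lambda|\xi_1\xi_2\xi_3|$ and $\sum\xi_j^2/\bar\xi_j=R^{-2}\xi_1\xi_2\xi_3$. Since $\sum\xi_j^3=3\xi_1\xi_2\xi_3$, this gives $\Omega=6(1-R^{-2})\re(\xi_1\xi_2\xi_3)$. Similarly $m=6R\,\ima\Lambda\,\ima(\la_1\bar\la_2)$, and \eqref{Om} follows.

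By \eqref{V}, $\bar V_j=6R^2(\la_1^2+\la_2^2+\la_3^2)-6X_j$, where
\[
X_j=A\la_j^2+2h\Lambda\bar\la_j,\qquad A=R^2-\bar\Lambda^2,\qquad |A|^2=h^2+4R^2\Gamma^2,\qquad \re A=h+2\Gamma^2 .
\]
The identity $X_l-X_n=(\la_l-\la_n)\big(A(\la_l+\la_n)-2h\la_j\big)$ proves \eqref{dV}.

Finally, $\cD$ is a constant multiple of the determinant with rows $(1,X_j,\bar X_j)$. Let $d_{r,r'}$ be the determinant with rows $(1,\la_j^r,\la_j^{r'})$, and $d=d_{1,2}$. Then $|d|=R^{-3}|\xi_1\xi_2\xi_3|$ and
\[
d_{2,1}=-d,\quad d_{-1,1}=-\frac d\Lambda,\quad d_{-1,-2}=-\frac d{\Lambda^2},\quad d_{2,-2}=\frac d{\Lambda^2}\prod_{l<n}(\la_l+\la_n)=-\frac{8\varpi d}\Lambda .
\]
The determinant therefore equals $-(d/\Lambda)(8\varpi|A|^2+4h\re A+4h^2)$, which is \eqref{D}.
\end{proof}

\subsection{Sublevel sets}
Let $\cB$ be a set of triples. Its section at $\xi_j$ is the set of corresponding values of $\xi_l$. We denote by $S_j(\ell)$ the supremum, over $\xi_j$ and $\sigma\in\R$, of the area of the section of $\cB\cap\{|\Omega-\sigma|\le\ell\}$. For fixed $\xi_j$, the angles $(\al_j,\al_l)$ are coordinates on each of the two half-planes determined by $\xi_j$, and
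\be\label{Jac}
d\xi_l=2R\,\frac{|\xi_l||\xi_n|}{|\xi_j|}\,d\al_j\,d\al_l .
\ee

\begin{lem}\label{Sub}
Fix $\xi_j$.
\begin{enumerate}
\item The set of $\al_j$ with $g\le g_0$ and $k_j\ge k_0$ has measure $O(g_0|\xi_j|/k_0)$. If $|\xi_j|\lesssim1$, the set of $\al_j$ with $g\le g_0$ has measure $O(g_0^{1/2})$.
\item Fix also $\al_j$. The set of $\al_l$ with $\min(\sin\al_l,\sin\al_n,\Gamma)\le r$ has measure $O(r)$. Its subset where $|\Omega|\ge L_0$ and $|\Omega-\sigma|\le1/T$ has measure $O(r(TL_0)^{-1/2})$.
\item If $|V_l-V_n|\ge d$ on $\cB$, and every section is covered by $O(1)$ discs of radius $r$, then $S_j(\ell)\lesssim\ell r/d$.
\end{enumerate}
\end{lem}

\begin{proof}
Item 1 follows from $R^{-1}=2|\xi_j|^{-1}\sin\al_j$, since $g\le g_0$ confines both $R^{-1}$ and $R^{-2}$ to intervals of length $O(g_0)$. In item 2, $R,\la_l,\la_n$ are fixed, so $\Gamma=|\sin(2\al_l+\mathrm{const})|$ and $|\Omega|=\mathrm{const}\cdot\Gamma\sin\al_l\sin\al_n$. The first set consists of $O(1)$ intervals of length $O(r)$, on which
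\[
-\pd_{\al_l}^2\ln|\Omega|=\sin^{-2}\al_l+\sin^{-2}\al_n+4\Gamma^{-2}\ge r^{-2}.
\]
On the subset, $\ln|\Omega|$ ranges in an interval of length $O(1/(TL_0))$, and the claim follows. Item 3 is the coarea formula: the gradient of $\Omega$ in $\xi_l$ is $V_l-V_n$, and its level curves are algebraic of bounded degree, so they have length $O(r)$ in a disc of radius $r$.
\end{proof}

\section{Strichartz and convolution estimates}\label{S3}

Let $T$ be large and $L_1,L_2,L_3\ge1/T$. Let $L$ be the largest of these three numbers and $L'$ the second largest. For a set $\cB$ of triples, we denote by $K$ the best constant in
\[
\int_{\substack{\xi_1+\xi_2+\xi_3=0\\ \sigma_1+\sigma_2+\sigma_3=\Omega}}\mathbf 1_{\cB}\,|m|\prod_{j=1}^3f_j(\xi_j,\sigma_j)\ \le\ K\prod_{j=1}^3L_j^{1/2}\|f_j\|_{L^2},
\]
where $f_j\ge0$ is supported in $|\sigma|\le L_j$. We may always assume that $|\Omega|\le3L$ on $\cB$. We put $\mm=\sup_\cB|m|$.

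\begin{lem}\label{Conv}
For every $j$,
\begin{align}
K^2&\lesssim \mm^2(LL')^{-1}S_j(\infty)\le\mm^2\,TL^{-1}S_j(\infty),\label{K1}\\
K^2&\lesssim \mm^2\,TL_j^{-1}S_j(1/T),\label{K2}\\
K^2&\lesssim \mm^2\,T^{1/4+}L^{-1},\label{K3}\\
K^2&\lesssim \mm^2(NL_j)^{-1}\qquad\text{if }|\xi_l|\sim|\xi_n|\sim N\gg1\text{ on }\cB,\label{K4}\\
K^2&\lesssim \mm^2\big(\inf\nolimits_\cB|\cD|\big)^{-1}.\label{K5}
\end{align}
\end{lem}

\begin{proof}
For fixed frequencies, the integral in the $\sigma_j$ is $\lesssim(\min L_j)^{1/2}\prod\|f_j(\xi_j,\cdot)\|_{L^2}$. The Cauchy-Schwarz inequality in the frequencies then gives \eqref{K1}. For fixed $(\xi_j,\sigma_j)$, the admissible $(\xi_l,\sigma_l)$ form a set of measure
\[
\lesssim\min(L_l,L_n)\,S_j(L_l+L_n)\lesssim L_lL_nTS_j(1/T),
\]
and Cauchy-Schwarz gives \eqref{K2}.

By \cite[Proposition 2.1]{KM2}, $\|U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-a}$ for $a<\frac34$ close to $\frac34$. The $TT^*$ argument and H\"older's inequality in time yield $\|U(t)f\|_{L^4(I\times\R^2)}\lesssim T^{1/16+}\|f\|_{L^2}$ when $|I|=T$. We cover the time axis by such intervals, using cutoffs with spectrum in $[-1/T,1/T]$, and apply the transfer principle on each of them. Placing the factor with the largest $L_j$ in $L^2$ and the other two in $L^4$, we get \eqref{K3}. At frequency $N\gg1$ the rescaled symbol $N^{-3}p(N\xi)$ is a small smooth perturbation of $2\re\xi^3$, whose Hessian is nondegenerate on $|\xi|\sim1$. Stationary phase gives the decay $(N|t|)^{-1}$, hence the global $L^4$ estimate with constant $N^{-1/4}$, and \eqref{K4}.

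For \eqref{K5} we use the following case of the main theorem of \cite{Du}. Let $\mathcal M$ be a smooth open subset of a three-dimensional real algebraic variety, and let $\pi_1,\pi_2,\pi_3$ be linear maps to $\R^2$. Then
\[
\int_{\mathcal M}\prod_{j=1}^3|F_j\circ\pi_j|\,\frac{d\mathcal H^3}{\mathrm{BL}}\lesssim\prod_{j=1}^3\|F_j\|_{L^2(\R^2)}.
\]
Here $\mathrm{BL}$ is, at each point, the best constant in the unweighted inequality on the tangent space, and the implicit constant depends only on the ambient dimension and the degree. For almost every $\sigma$ this applies to $\mathcal M=\{\Omega=\sigma\}$, which has bounded degree, with $\pi_j=\xi_j$. The tangent space is $(V_1-V_3)\cdot d\xi_1+(V_2-V_3)\cdot d\xi_2=0$. Taking the scalar products with $V_1-V_3$ and $V_2-V_3$ as coordinates in each plane, the classical Loomis-Whitney inequality gives $\mathrm{BL}\lesssim|\nabla\Omega|\,|\cD|^{-1/2}$. Hence
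\[
\int\delta(\Omega-\sigma)\,|\cD|^{1/2}\prod_j|F_j(\xi_j)|\,d\xi_1d\xi_2\lesssim\prod_j\|F_j\|_{L^2},
\]
uniformly in $\sigma$. We take $F_j=f_j(\cdot,\sigma_j)$ and $\sigma=\sigma_1+\sigma_2+\sigma_3$, and integrate in the $\sigma_j$.
\end{proof}

\section{Bilinear estimates}\label{S4}

\subsection{Some notation}
Fix $0<\eta<\frac1{100}$ with $s\ge-1+10\eta$, and let $\beta=\frac14+\eta$. We write $\hat u(\xi,\sigma)$ for the space-time Fourier transform of $U(-t)u(t)$. With $\mathsf L=|\sigma|+1/T$, define the weights
\[
\mathsf u=\min\big\{\jb{|\xi|^{-1}}^{1/5},\,T\mathsf L\big\},\qquad
\mathsf d=\jb\xi|\xi|^{-\beta}\mathsf L^{\beta-1/2},\qquad
\mathsf v=\jb\xi^s\min\{\mathsf u,\mathsf d\},
\]
and the spaces $Z=Z_T$ and $Y=Y_T$ with norms
\[
\|u\|_Z=\|\mathsf v\mathsf L^{1/2}\hat u\|_{L^2}+\|\jb\xi^s\hat u\|_{L^2_\xi L^1_\sigma},\qquad
\|f\|_Y=\|\mathsf v\mathsf L^{-1/2}\hat f\|_{L^2}+\|\jb\xi^s\mathsf L^{-1}\hat f\|_{L^2_\xi L^1_\sigma}.
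\]
Clearly $Z\subset C_tH^s$. We have $\mathsf u\ge1$ and
\be\label{wt}
\min\{\mathsf u,\mathsf d\}\gtrsim\min\big\{1,(\jb\xi^3/\mathsf L)^{1/4}\big\},\qquad
\mathsf d\gtrsim\mathsf u\quad\text{if }|\xi|+\mathsf L\lesssim1 .
\ee
Let $\chi\in C_0^\infty(\R)$ be equal to one on $[-2,2]$, and put $\cI f=\chi(t/T)\int_0^tU(t-t')f(t')\,dt'$. The weight $\mathsf v\mathsf L^{1/2}$ is $\lesssim\jb\xi^sT^{-1/2}\jb{T\sigma}^{3/2}$, and it changes at most by a factor $C\jb{T(\sigma-\sigma')}^2$ between $\sigma$ and $\sigma'$. Moreover, the Fourier transform of $\chi(t/T)\int_0^te^{it'\sigma'}dt'$ is
\[
O\Big(T\,\mathsf L(\sigma')^{-1}\big(\jb{T(\sigma-\sigma')}^{-10}+\jb{T\sigma}^{-10}\big)\Big).
\]
Consequently, smooth time cutoffs at scale $T$ are bounded on $Z$, and
\be\label{lin}
\|\chi(t/T)U(t)u_0\|_Z\lesssim\|u_0\|_{H^s},\qquad \|\cI f\|_Z\lesssim\|f\|_Y .
\ee

We fix an absolute constant $\kappa>0$, so small that all the factors $T^{C\kappa}$ below are at most $T^{1/1000}$. Let
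\[
\Pi=\big\{\xi:\ \dist(|\xi|,\{0,2\})\le T^{-1/20}\big\},\qquad
\cC=\big\{|m|\ge T^{-\kappa},\ \xi_1\in\Pi,\ \xi_2\notin\Pi,\ \xi_3\notin\Pi\big\},
\]
and let $\cC'$ be the set obtained from $\cC$ by exchanging the inputs. Let $\cC_0$ be the set of triples in $\cC$ whose output can be written as $\xi_1+\xi_2=e+e'$, with $|e|=|e'|=1$, in such a way that
\be\label{low}
|\xi_1|\le T^{-0.47}\quad\text{and}\quad|\xi_1\cdot e|\le T^{-0.4}|\xi_1|,
\ee
or
\be\label{two}
|\xi_1-2e|\le T^{-0.47}\quad\text{and}\quad\big||\xi_1|-2\big|\le T^{-0.9}.
\ee

\subsection{Statement of the result and proof}

\begin{prop}\label{Bil}
There is $\kappa_0\in(0,10^{-3})$ such that the following holds for large $T$. Let $\tilde B$ be a bilinear multiplier whose symbol is bounded by $|m|\mathbf 1_{\mathcal E}$, for some set $\mathcal E$ of triples.
\begin{enumerate}
\item In all cases, $\|\tilde B(u_1,u_2)\|_Y\lesssim T^{1/4+}\|u_1\|_Z\|u_2\|_Z$.
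\item If $\mathcal E$ does not meet $\cC\cup\cC'$, then $\|\tilde B(u_1,u_2)\|_Y\lesssim T^{1/4-\kappa_0}\|u_1\|_Z\|u_2\|_Z$.
\item If $\mathcal E$ does not meet $\cC_0\cup\cC'$ and $u_1=\chi(t/T)U(t)u_0$, then $\|\tilde B(u_1,u_2)\|_Y\lesssim T^{1/4-\kappa_0}\|u_0\|_{H^s}\|u_2\|_Z$.
\end{enumerate}
These bounds remain true when $\hat u_1,\hat u_2$ are replaced by their absolute values.
\end{prop}

\begin{proof}
Only absolute values are used below. Since $\jb{\xi_3}\lesssim\jb{\xi_1}+\jb{\xi_2}$, we may assume that $s=-1+10\eta$. We decompose dyadically in the frequencies $|\xi_j|$ and in the modulations $\mathsf L\sim L_j$. We order the indices so that $|\xi_a|\le|\xi_b|\le|\xi_c|$, and write
\[
|\xi_a|\sim M,\qquad |\xi_b|\sim|\xi_c|\sim N .
\]
By duality, a block contributes at most $C\cK\|u_1\|_Z\|u_2\|_Z$ to the first half of the $Y$ norm, where
\[
\cK=K\,\frac{\mathsf v_3}{\mathsf v_1\mathsf v_2}.
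\]
With one exception, case (b) of Step 2, we shall use only $\mathsf v_3\le\jb{\xi_3}^s\mathsf u_3$. Since $\mathsf u_3\ge1$, such bounds also control the second half of the $Y$ norm, by Cauchy-Schwarz in $\sigma$.

We record a remark for later use. If $\xi_a$ is an input, $L_a=L$ and $\mathsf u_a\sim TL$, then $L_b^{-1}\mathsf u_a^{-2}\lesssim L^{-1}$. In that case,
\be\label{rem}
\text{the bounds for $K$ obtained from \eqref{K2} or \eqref{K4} when $L_b=L$ hold for $K/\mathsf u_a$.}
\ee

\medskip\noindent
{\bf Step 1. Extreme blocks.}
If $L\gg\jb N^3$, then $L'\sim L$, and \eqref{K1} with $S_b(\infty)\lesssim M^2$ gives $K\lesssim|\xi_3|M/L$. By \eqref{wt},
\[
\cK\lesssim\min(M,1)\,\jb N^{-1-s}\big(\jb N^3/L\big)^{1/2},
\]
and the sum over these blocks is $O(T^{0+})$. From now on $L\lesssim\jb N^3$. In all cases \eqref{K1} gives $K\lesssim\mm TM$. This bound disposes of the blocks with $M\le(T\jb N)^{-10}$ and, when $N\lesssim1$, of the triples with $\Gamma\le T^{-10}$. For each $N$ there remain $O(\ln^C(T\jb N))$ blocks, also after the further decomposition in Step 3. It therefore suffices to bound a single block, with a negative power of $N$ when $N\gg1$.

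\medskip\noindent
{\bf Step 2. High frequencies.}
Let $N\gg1$. Then $R\gg1$ and $g\sim1$, so \eqref{Om} gives
\[
\mm\lesssim\min\big\{|\xi_3|,\ L/|\xi_1\xi_2|\big\}.
\]
Also $\mathsf v_b\sim\mathsf v_c\sim N^s$ by \eqref{wt}. We claim that
\be\label{hi}
K\lesssim\mm\,L^{-1/2}M^{1/2}N^{-1}\quad\text{if }L\in\{L_b,L_c\},\qquad
K\lesssim\mm\,(LN)^{-1/2}\quad\text{if }L=L_a .
\ee
The second bound is \eqref{K4}, and so is the first if $M\sim N$. If $M\ll N$, then $|V_a-V_b|\sim|V_a-V_c|\sim N^2$, and we use \eqref{K2} and Lemma \ref{Sub}(3) with $r\sim M$.

(a) Let $a=3$ and $L\in\{L_b,L_c\}$. From $\mm\lesssim(LM)^{1/2}N^{-1}$ we get $K\lesssim MN^{-2}$, hence $\cK\lesssim\jb M^{1+s}N^{-2-2s}\lesssim N^{-1-s}$.

(b) Let $a=3$ and $L=L_a$. We use $\mathsf v_3\le\jb{\xi_3}^s\mathsf d_3$ and $\mm\lesssim M^\beta(L/N^2)^{1-\beta}$, and get $\cK\lesssim\jb M^{1+s}N^{-2-2s+2\eta}\lesssim N^{-8\eta}$. For the second half of the $Y$ norm we note that $\mm/L_3\lesssim N^{-2}$. By Young's inequality, it is bounded by $\jb M^sMN^{-2-2s}\lesssim N^{-1-s}$ times the product of the norms $\|\jb\xi^s\hat u_j\|_{L^2_\xi L^1_\sigma}$.

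(c) Let $a\ne3$ and $L\in\{L_b,L_c\}$. From $\mm\lesssim(L/M)^{1/2}$ we get $K\lesssim N^{-1}$. By \eqref{wt}, $\cK\lesssim N^{-1}\jb M^{-s}(N/\jb M)^{3/4}\lesssim N^{-1-s}$.

(d) Let $a\ne3$ and $L=L_a$. If $\mathsf d_a\le\mathsf u_a$, the bound $\mm\lesssim N^{1-2\beta}(L/M)^\beta$ gives $\cK\lesssim N^{-2\eta}$. Suppose $\mathsf u_a<\mathsf d_a$. If $\mathsf u_a\sim TL$, then \eqref{rem} reduces us to (c). Otherwise $\mathsf u_a\sim\jb{M^{-1}}^{1/5}$, and $\mm\lesssim(L/M)^{1/2}$ together with \eqref{hi} and \eqref{K1} gives
\[
K\lesssim\min\big\{(MN)^{-1/2},(TM)^{1/2}\big\}.
\]
For $M\ge1$ the first term yields $\cK\lesssim N^{-1-s}$. For $M\le1$ the geometric mean with exponents $0.7$ and $0.3$ yields $\cK\lesssim T^{0.15}N^{-0.35}$.

The high frequencies thus contribute $O(T^{1/5})$.

\medskip\noindent
{\bf Step 3. Bounded frequencies, near the resonances.}
From now on $N\lesssim1$ and $L\lesssim1$, so $\mathsf v_j\sim\mathsf u_j$. Put $k=k_b$. Since $\al_a\le\al_b\le\al_c\le\pi-\al_b$ and $\sin\al_a=\sin(\al_b+\al_c)$, we have
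\[
k_a\ge\tfrac12,\qquad k_c\le k,\qquad M\lesssim kN,\qquad\text{hence}\qquad|m|\lesssim\mu:=\Gamma kN .
\]
We call a triple \emph{rectangular} if $k_c\le k/10$ and $g\le\frac12$, and \emph{ordinary} otherwise. A rectangular triple satisfies $R\sim N\sim1$, $M\sim k$ and $\sin(\al_c-\al_a)\sim1$. Put
\[
g_*=\Gamma k^2\quad\text{(ordinary triples)},\qquad g_*=\Gamma^{1/2}k\min(k,\Gamma)\quad\text{(rectangular triples)}.
\]
A triple is \emph{near} if $g\le c_0g_*$, where $c_0$ is a small absolute constant, and \emph{far} otherwise. We split each block according to these types, and dyadically in $\Gamma$ and $k$. Far blocks are also split dyadically in $g$. The same letters denote the dyadic sizes.

We claim that for any subset of a near block,
\be\label{near}
K\lesssim(T\mm)^{1/4},\qquad\text{hence}\qquad\cK\lesssim|\xi_3|^{-1/5}K\lesssim T^{1/4}\mm^{1/20}.
\ee
In a near block $R\sim1$ and $|h|\lesssim c_0\min(k^2,\Gamma k)$. By \eqref{D},
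\be\label{Dt}
|\cD|\sim MN^2\Gamma^2|\tilde\cD|,\qquad \tilde\cD=4R^2\varpi+h+h^2\Gamma^{-2}(1+\varpi).
\ee
Fix $\xi_b$. Since $g\lesssim L/(\Gamma MN^2)$, Lemma \ref{Sub}(1) confines $\al_b$ to a set of measure $O(L/(\mu M))$. If for each $\al_b$ the admissible $\al_a$ have measure $O(\ell)$, then \eqref{Jac} and \eqref{K1} give
\be\label{nearC}
K^2\lesssim\mm^2T\ell/\mu .
\ee
We can always take $\ell=M$.

In an ordinary near block $|\varpi|\sim k^2$, so $|\cD|\sim M\mu^2$. Multiplying \eqref{K5} by \eqref{nearC} with $\ell=M$, we find $K^4\lesssim T\mm^4\mu^{-3}\lesssim T\mm$.

In a rectangular near block, at fixed $\xi_b$ and $\al_b$, we have $\pd_{\al_a}\varpi=k\sin(\al_c-\al_a)\sim k$ and $h^2\Gamma^{-3}\lesssim c_0^2k^2$. Therefore $\pd_{\al_a}\tilde\cD\sim k$ on the $O(1)$ intervals that make up the block. The condition $|\cD|\le\ell\mu^2$ implies $|\tilde\cD|\lesssim\ell k$, so it confines $\al_a$ to a set of measure $O(\ell)$. We use \eqref{nearC} where this condition holds and \eqref{K5} where it fails, with $\ell=(T\mu)^{-1/2}$. Again $K^4\lesssim T\mm^4\mu^{-3}$. This proves \eqref{near}.

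\medskip\noindent
{\bf Step 4. Bounded frequencies, far from the resonances.}
In a far block $g\gtrsim g_*$ and $|\Omega|\sim L_0:=\Gamma gMN^2\lesssim L$. Note that $\mu^2/L_0=\Gamma k^2/(gM)$. Put $\rho=M$ in the ordinary case and $\rho=\min(M,\Gamma)$ in the rectangular case.

Let $\Theta_j$ bound the measure of the admissible $\al_j$ for fixed $\xi_j$. By Lemma \ref{Sub}(1), $\Theta_a\lesssim gM$ and $\Theta_b\lesssim gN/k$. In the rectangular case also $\Theta_b,\Theta_c\lesssim g^{1/2}$. In the ordinary case $\Theta_c\lesssim gN/k$: either $k_c\sim k$, or $g>\frac12$ and $R\sim N$, and then $gN\gtrsim1$. From \eqref{Jac} and Lemma \ref{Sub}(2) we obtain
\be\label{Sfar}
\begin{gathered}
S_b(\infty)\lesssim M\rho\,gN/k,\qquad S_a(1/T)\lesssim gN^3(TL_0)^{-1/2},\\
S_j(1/T)\lesssim M\rho\,\Theta_j(TL_0)^{-1/2}\quad(j=b,c).
\end{gathered}
\ee

Suppose first that $L\in\{L_b,L_c\}$. In the ordinary case $L_0\gtrsim\mu^2M$, and \eqref{K2} gives $K^2\lesssim T\mu M(TL_0)^{-1/2}$. In the rectangular case it gives $K^2\lesssim(TM)^{1/2}\Gamma^{1/2}M\rho/g$. In both cases
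\be\label{f1}
K\lesssim(TM)^{1/4}.
\ee

Suppose next that $L=L_a$. We claim that
\be\label{f2}
K\lesssim\frac{\mm}{\Gamma M}\,(TM)^{1/4}.
\ee
Write $K'=K\Gamma M/\mm$. If $g\gtrsim\Gamma$, then \eqref{K2} and \eqref{Sfar} give $K'^2\lesssim(TM\Gamma/g)^{1/2}$, as required. If $g\ll\Gamma$, then $R\sim1$ and $|V_b-V_c|\gtrsim\Gamma M$ by \eqref{dV}. The sections at $\xi_a$ are covered by $O(1)$ discs of radius $N(k+g)$. This is trivial for $k\sim1$; for small $k$ it follows from $|\xi_c|=2+O(g+k^2)$ and $\al_b=\frac\pi2+O(k)$. Now \eqref{K2} with Lemma \ref{Sub}(3), and \eqref{K1} with \eqref{Sfar}, give
\[
K'^2\lesssim\frac{k+g}{gN},\qquad K'^2\lesssim\frac{T\Gamma M^2\rho}{kN},\qquad\text{so}\qquad
K'^4\lesssim TM\,\frac{\Gamma M\rho}{N^2}\Big(\frac1g+\frac1k\Big).
\]
Since $\Gamma M\rho N^{-2}\lesssim g_*\lesssim\min(g,k)$, this proves \eqref{f2}.

Finally, whichever modulation is the largest, \eqref{K3} and \eqref{K1} give
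\[
K^2\lesssim T^{1/4+}\Gamma^{-1/2}M^{-1},\qquad K^2\lesssim T\mu\rho,
\]
and the factor $\Gamma^{-1/2}$ can be omitted in the ordinary case. We have $\mu\rho\le\Gamma NM$ always, and $\mu\rho\lesssim\Gamma^2$ in the rectangular case. Geometric means with exponents $(\frac23,\frac13)$ and $(\frac45,\frac15)$ yield
\be\label{f3}
K\lesssim T^{1/4+}(N/M)^{1/6},\qquad K\lesssim T^{1/5+}M^{-1/2}.
\ee

We now insert the weights. If $a=3$, then $\mm\lesssim\Gamma M$. Thus \eqref{f1}, \eqref{f2} and \eqref{rem} give $\cK\lesssim M^{-1/5}(TM)^{1/4}$, unless $\xi_a$ is an input with $L_a=L$ and $\mathsf u_a\sim M^{-1/5}$. In that case $\cK\lesssim(M/N)^{1/5}K$, and \eqref{f2} and \eqref{f3} give
\[
\cK\lesssim T^{1/4+}\min\big\{(M/N)^{1/30},\ (N/M)M^{1/4}\big\}\le T^{1/4+}M^{1/124}.
\]
Hence every far block satisfies
\[
\cK\lesssim\min\big\{T^{1/4+}M^{1/124},\ T^{1/5+}M^{-7/10}\big\}\lesssim T^{1/4-1/2000+}.
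\]
Together with Steps 1--3, this proves item 1.

\medskip\noindent
{\bf Step 5. The critical interactions.}
By \eqref{near} and the previous steps, for items 2 and 3 it remains to consider near triples with $|m|\ge T^{-\kappa}$. For these, $\Gamma$, $k$, $N$, $k_3$ and $|\xi_3|$ are $\gtrsim T^{-\kappa}$, and $\cK\lesssim T^\kappa K$. By \eqref{K5}, \eqref{K3} and \eqref{nearC}, we have $K\lesssim T^{0.245}$ outside the region
\[
|\cD|\le T^{-0.49},\qquad L\le T^{-1/5},\qquad M\ge T^{-0.51}.
\]
We restrict ourselves to this region.

In the ordinary case, $|\cD|\sim M\mu^2$ forces $M\le T^{-0.48}$. So $\xi_a\in\Pi$ and $a\ne3$. In the rectangular case $M\gtrsim T^{-\kappa}$, and \eqref{Om} and \eqref{Dt} give
\be\label{rect}
|h|\lesssim T^{C\kappa}L,\qquad k_c\lesssim T^{C\kappa}(L+T^{-0.49}).
\ee
So $c\ne3$, and $\xi_c\in\Pi$ by \eqref{edge}. In both cases the two other indices $j$ satisfy
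\be\label{other}
|\xi_j|\gtrsim T^{-\kappa},\qquad k_j\gtrsim k,\qquad 4-|\xi_j|^2\gtrsim k^2\gtrsim T^{-2\kappa},
\ee
where we used \eqref{edge} and $|h|\lesssim c_0k^2$. Thus the triple belongs to $\cC\cup\cC'$, and item 2 is proved.

For item 3 we may assume that the triple is in $\cC$, so that \eqref{other} holds for $j=2,3$. The part of $u_1$ with $L_1>T^{-0.99}$ has norm $O(T^{-1}\|u_0\|_{H^s})$ in $Z$ and is covered by item 1. Let $L_1\le T^{-0.99}$.

Suppose that $L\ge T^{-0.96}$. Then $L=L_j$ with $j\in\{2,3\}$, and $|V_l-V_n|\gtrsim T^{-C\kappa}$ by \eqref{dV}, \eqref{other} and $|h|\lesssim c_0\Gamma k$. The sections at $\xi_j$ are covered by $O(1)$ discs of radius $T^{C\kappa}(L+T^{-0.48})$. In the ordinary case this follows from the bound on $M$. In the rectangular case \eqref{rect} determines $\al_j$ and $\al_1$ to this accuracy. By \eqref{K2} and Lemma \ref{Sub}(3),
\[
K^2\lesssim T^{C\kappa}(1+T^{-0.48}L^{-1})\lesssim T^{0.48+C\kappa},
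\]
which suffices.

Suppose finally that $L\le T^{-0.96}$. Then $|h|\lesssim T^{C\kappa}L/M\le T^{-0.44}$. Since $-\xi_3=R(\la_2-\la_1)$ satisfies \eqref{other}, we can write $-\xi_3=e+e'$ with unit vectors such that $e=\la_2+O(T^{C\kappa}|h|)$. In the ordinary case, the identity $\xi_1\cdot\la_2=|\xi_1|^2/(2R)$ gives \eqref{low}. In the rectangular case, $|\la_2+\la_3|=2k_1$, \eqref{rect} and \eqref{edge} give \eqref{two}. The triple is therefore in $\cC_0$, which is excluded.
\end{proof}

\section{Long time existence}\label{S5}

In this section we prove the first part of Theorem \ref{Main}. We put
\[
T=c\,\ve^{-4}|\ln\ve|^3,\qquad\delta=\kappa_0/100,
\]
so that $\ve T^{1/4}\lesssim T^{0+}$. The constant $c$ is fixed in Step 3 below, and then $\ve_0$ is taken small.

\subsection{An improved a priori estimate}

\begin{prop}\label{Apriori}
Let $T'\le2T$ and let $v\in C([0,T'];H^\infty)$ solve \eqref{NV}, with $\|v_0\|_{H^s}\le\ve$. Assume that $v$ has an extension $\tilde v\in C(\R;H^\infty)$, compactly supported in time, with $\|\tilde v\|_{Z_T}\lesssim\ve T^{17\delta}$. Then
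\[
\|v(T')\|_{H^s}\lesssim\ve\exp\big(C(\ve^4T')^{1/3}\big).
\]
\end{prop}

\begin{proof}
All equations below are understood on $[0,T']$.

\medskip\noindent
{\bf Step 1. Reduction to a linear equation.}
Let $v^0=\chi(t/T)U(t)v_0$, and let $B_{\mathcal E}$ be the operator with symbol $im\mathbf 1_{\mathcal E}$. Call $f$ \emph{negligible} if $\|f\|_Y\lesssim\ve T^{-\kappa_0/3}$. By Proposition \ref{Bil}(2), the difference $B(\tilde v,\tilde v)-2B_{\cC}(\tilde v,\tilde v)$ has norm $O(\ve T^{34\delta-\kappa_0+})$ in $Y$. The outputs of $\cC$ are not in $\Pi$, so $v^1:=\mathbf 1_\Pi(D)\cI B(\tilde v,\tilde v)$ obeys the same bound in $Z$. On $[0,T']$ we have $B_\cC(\tilde v,\tilde v)=B_\cC(v^0+v^1,\tilde v)$. The term $B_\cC(v^1,\tilde v)$ is negligible by Proposition \ref{Bil}(1), and $B_{\cC\setminus\cC_0}(v^0,\tilde v)$ is negligible by Proposition \ref{Bil}(3). Therefore
\be\label{red}
(\pd_t+ip(D))v=2B_{\cC_0}(v^0,\tilde v)+f,\qquad f\text{ negligible}.
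\ee

\medskip\noindent
{\bf Step 2. Localization in frequency.}
For unit vectors $e,e'$ with arguments $\theta,\theta'$, define
\[
\ga(e,e')=24\sin(\theta-\theta')\sin(2\theta+\theta').
\]
We need four identities, all consequences of \eqref{m} and \eqref{V}.
\begin{enumerate}
\item[(i)] If $\xi_1+\xi_2=e+e'$, then $m=\ga/4$ for $\xi_1=2e$, and $m\to-\ga/4$ as $\xi_1\to0$ along $ie\R$.
\item[(ii)] At the four points $\pm e\pm e'$ the group velocity takes the same value $V_0$, with $\bar V_0=6(e^2+e'^2+\bar e^2\bar e'^2)$.
\item[(iii)] At $\pm2e$, and in the limit $\xi\to0$ along $ie\R$, the group velocity equals $V_0-\ga e$. Indeed, its conjugate is $6(2e^2+\bar e^4)$, and $6(e'^2-e^2)(1-\bar e^4\bar e'^2)=\ga\bar e$.
\item[(iv)] At $\pm e\pm e'$ the second derivative of $p$ in the direction $ie$ is $\pm\ga$. Indeed, $\pd_\theta V_0=-24\sin(2\theta+\theta')\,e'$, so that $ie\cdot\pd_\theta V_0=\ga$.
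\end{enumerate}
By (i), a triple in $\cC_0$ has $m=\pm\ga/4+O(T^{-0.4})$. In particular $|\sin(\theta-\theta')|\gtrsim T^{-\kappa}$ for its output.

Let $\varrho=T^{-0.4}$. Take a partition $\sum_l\zeta_l^2=1$ on the unit circle by even functions with bounded overlap and Lipschitz constant $O(1/\varrho)$, with $\zeta_l$ supported within distance $\varrho$ of two points $\pm e_l$. A \emph{cell} is a pair $(e,e')=(e_l,e_{l'})$ with $l<l'$ and $|\sin(\theta-\theta')|\ge T^{-2\kappa}$. For a cell and $\iota=(\iota_1,\iota_2)\in\{\pm1\}^2$, put $\xi^\iota=\iota_1e+\iota_2e'$. Define $\zeta^\iota(\tilde e+\tilde e')=\zeta_l(\tilde e)\zeta_{l'}(\tilde e')$ for unit vectors $\tilde e$ near $\iota_1e$ and $\tilde e'$ near $\iota_2e'$, and $\zeta^\iota=0$ elsewhere. Let $W=(\zeta^\iota(D)v)_\iota$, a function with values in $\Com^4$.

The sum of $(\zeta^\iota)^2$ over all cells and signs is at most one, and it equals one at the outputs of $\cC_0$. At all other frequencies $v=v^0+\cI f$ by \eqref{red}. Hence
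\be\label{sumW}
\|v(t)\|_{H^s}\lesssim\ve+\Big(\sum_{\rm cells}\|W(t)\|_{L^2}^2\Big)^{1/2}.
\ee

For a given cell write $\ga=\ga(e,e')$ and $\ga'=\ga(e',e)$. We define a $4\times4$ matrix potential $P(t,z)$. Its entry $(\iota,\iota')$ is zero unless $\iota_2=\iota_2'$ and $|\ga|\ge T^{-\kappa}$. In that case it is $\pm\frac i2\ga\,\mathbf 1_S(D)v^0$, with the sign given by (i) for the pair $(\iota_1e,\iota_2e')$, and
\be\label{Sset}
S=\begin{cases}
\{|\xi|\le\varrho,\ |\xi\cdot e|\le C\varrho|\xi|\}&\text{if }\iota_1'=\iota_1,\\
\{|\xi\cdot e-2\iota_1|\le C\varrho^2,\ |\xi\cdot ie|\le C\varrho\}&\text{if }\iota_1'=-\iota_1 .
\end{cases}
\ee
We define $P'$ in the same way, with the roles of $e$ and $e'$ exchanged. We claim that
\be\label{sys}
(\pd_t+ip(D))W=(P+P')W+F,\qquad\Big(\sum_{\rm cells}\|F\|_Y^2\Big)^{1/2}\lesssim\ve T^{-\kappa_0/3}.
\ee

Indeed, $F^\iota$ is the sum of $\zeta^\iota(D)f$ and of a bilinear multiplier applied to $(v^0,\tilde v)$. The symbol of this multiplier is $2im\mathbf 1_{\cC_0}\zeta^\iota(\xi_1+\xi_2)$ minus a sum of terms $\pm\frac i2\ga\mathbf 1_S(\xi_1)\zeta^{\iota'}(\xi_2)$ and their analogues for $P'$. The sets $S$ in this sum are disjoint. On the support of each term, its coefficient is $2im(1+O(T^{C\kappa}\varrho))$ by (i), and $\xi_2\notin\Pi$. Thus outside $\cC_0$ the symbol is $O(|m|)$, and it vanishes on $\cC'$.

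Consider now a triple in $\cC_0$ at which the symbol is not zero. By \eqref{low} or \eqref{two}, $\xi_1$ belongs to exactly one of the sets $S$, and the corresponding entry is present because $|m|\ge T^{-\kappa}$. Up to an error $T^{-0.47}$, the input $\xi_2$ is either equal to the output or obtained from it by reversing one of the two unit vectors. Since the $\zeta_l$ are even,
\[
\zeta^{\iota'}(\xi_2)=\zeta^\iota(\xi_1+\xi_2)+O(T^{C\kappa-0.07}).
\]
So the symbol is $O(T^{-1/20}|m|)$ on $\cC_0$. At each triple only $O(1)$ of the symbols are nonzero, so their square function obeys the same bounds. Minkowski's inequality and items 1 and 3 of Proposition \ref{Bil} now give \eqref{sys}. Note that $W^\iota$ and $F^\iota$ have spatial frequencies within $O(\varrho)$ of $\xi^\iota$.

\medskip\noindent
{\bf Step 3. The system in a tube.}
Fix a cell, and write $z=x_1e+x_2\,ie=x_1'e'+x_2'\,ie'$. Let $q^\iota$ be the second order Taylor polynomial of $p$ at $\xi^\iota$, and let $q=\operatorname{diag}(q^\iota)$. Put
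\[
\|u\|_\cS=\|u\|_{L^\infty_tL^2}+|\ga|^{1/8}\|u\|_{L^8_tL^4_{x_2}L^2_{x_1}}+|\ga'|^{1/8}\|u\|_{L^8_tL^4_{x'_2}L^2_{x'_1}}.
\]
After a Fourier transform in $x_1$, the flow of $q^\iota$ is by (iv) a one-dimensional Schr\"odinger flow in $x_2$ with coefficient $\pm\ga/2$, up to translations and phases. The one-dimensional Strichartz estimate and Minkowski's inequality give $\|e^{-itq(D)}u_0\|_\cS\lesssim\|u_0\|_{L^2}$, with an absolute constant. The corresponding inhomogeneous estimates follow by duality and the Christ-Kiselev lemma \cite{CK}.

Let $\phi_n(t,z)=\phi(T^{-0.7}(z-tV_0)-n)$ for $n\in\mathbb Z^2$, where $\phi\in C_0^\infty$ and $\sum_n\phi_n^2=1$. We claim that
\be\label{tube}
\|P\,\mathbf 1_{\supp\phi_n}\|_{L^2_tL^2_{x_2}L^\infty_{x_1}}\lesssim|\ga|^{1/2}\ve .
\ee
This is a local smoothing estimate of the type in \cite{KPV}. We may assume $|\ga|\ge T^{-\kappa}$. Let $u(t,z)=(\mathbf 1_S(D)U(t)v_0)(z+tV_0)$. By (iii), the derivative of $p(\xi)-V_0\cdot\xi$ in the direction $e$ is $-\ga+O(\varrho)$ on $S$. Each line parallel to $e$ meets $S$ in an interval. Changing variables along these lines and using Plancherel's identity in $(t,x_2)$, we get
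\[
\sup_{x_1}\|u\|_{L^2_{t,x_2}}\lesssim|\ga|^{-1/2}\ve .
\]
By \eqref{Sset}, the same bound with an additional factor $\varrho^2=T^{-0.8}$ holds for $\pd_{x_1}u$ or for $(\pd_{x_1}-2i\iota_1)u$. The Sobolev inequality in $x_1$ on an interval of length $O(T^{0.7})$ proves \eqref{tube}.

Let $b_n(t)$ be the sum of $|\ga|^{-1/4}\|P(t)\mathbf 1_{\supp\phi_n}\|_{L^2_{x_2}L^\infty_{x_1}}$ and of the analogous quantity for $P'$; a term is omitted if its potential is zero. Then $\|b_n\|_{L^2}\lesssim\ve$, and by H\"older's inequality
\be\label{count}
\int_0^{T'}b_n(t)^{4/3}\,dt\lesssim(\ve^4T')^{1/3}.
\ee
Suppose that $u$ and $u_*$ are supported in $\supp\phi_n$ and that
\[
(\pd_t+iq(D))u=(P+P')(u+u_*)+G .
\]
Multiplication by $L^{4/3}_tL^2_{x_2}L^\infty_{x_1}$ maps $L^8_tL^4_{x_2}L^2_{x_1}$ into its dual. So on any interval $I=[t_0,t_1]\subset[0,T']$,
\[
\|u\|_{\cS(I)}\lesssim\|u(t_0)\|_{L^2}+\|b_n\|_{L^{4/3}(I)}\|u+u_*\|_{\cS(I)}+\|G\|_{L^1_IL^2}.
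\]
By \eqref{count}, $[0,T']$ can be divided into $O(1+(\ve^4T')^{1/3})$ intervals on which $\|b_n\|_{L^{4/3}}$ is below a small absolute constant. Iterating, we obtain
\be\label{gron}
\|u\|_{L^\infty L^2}\lesssim\mathcal A\,\big(\|u(0)\|_{L^2}+\|u_*\|_\cS+\|G\|_{L^1L^2}\big),\qquad\mathcal A=\exp\big(C(\ve^4T')^{1/3}\big).
\ee
Here $C$ depends only on $s$. We now fix $c$ so small that $\mathcal A\le T^{\delta/2}$.

\medskip\noindent
{\bf Step 4. Summation over the tubes.}
Consider the operators
\[
\mathcal R_n=[\pd_t+iq(D),\phi_n]+i\phi_n(q-p)(D).
\]
We have $(\pd_t+V_0\cdot\nabla)\phi_n=0$, and the second and third derivatives of $p$ are $O(T^{C\kappa})$ near $\xi^\iota$. So if each $X^\iota$ has frequencies within $O(\varrho)$ of $\xi^\iota$, then by (ii)
\be\label{comm}
\Big(\sum_n\|\mathcal R_nX\|_{L^1L^2}^2\Big)^{1/2}\lesssim T^{1+C\kappa}\big(\varrho T^{-0.7}+T^{-1.4}+\varrho^3\big)\|X\|_{L^\infty L^2}\lesssim T^{-1/20}\|X\|_{L^\infty L^2}.
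\ee
In particular, a free wave with such frequencies satisfies $\sum_n\|\phi_nU(t)X_0\|_\cS^2\lesssim\|X_0\|_{L^2}^2$.

Split $\cI F=W_0+W_1$, where $W_0$ is the part with $|\sigma|\le1$. Writing $W_0$ as a superposition of modulated free waves, we get
\[
\Big(\sum_n\|\phi_nW_0\|_\cS^2\Big)^{1/2}\lesssim\|\hat W_0\|_{L^1_\sigma L^2_\xi}\lesssim(\ln T)\|F\|_Y .
\]
The sets \eqref{Sset} have area $O(\varrho^3)$, so $\|P+P'\|_{L^\infty}\lesssim\ve T^{-0.6}$. Hence
\[
\Big(\sum_n\|\phi_n(P+P')W_1\|_{L^1L^2}^2\Big)^{1/2}\lesssim\ve T^{-0.1}\|W_1\|_{L^2_{t,z}}\lesssim\|F\|_Y .
\]
Let $X=W-\cI F$. We apply \eqref{gron} with
\[
u=\phi_nX,\qquad u_*=\phi_nW_0,\qquad G=\mathcal R_nX+\phi_n(P+P')W_1,
\]
and sum the squares over $n$. Since $\mathcal AT^{-1/20}\ll1$, the term \eqref{comm} is absorbed, and we obtain
\[
\|W\|_{L^\infty L^2}\lesssim\mathcal A\,\big(\|W(0)\|_{L^2}+(\ln T)\|F\|_Y\big).
\]
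It remains to sum the squares over the cells and to use \eqref{sys} and \eqref{sumW}.
\end{proof}

\subsection{Proof of Theorem \ref{Main}, part 1}
Assume first that $v_0\in H^\infty$. Let $T_0=T^{1-8\delta}$. If $\|u_0\|_{H^s}\le\ve T^\delta$, then $T_0^{1/4+}\|u_0\|_{H^s}\ll1$. By \eqref{lin} and Proposition \ref{Bil}(1), both applied with $T_0$ in place of $T$, the map
\[
u\mapsto\chi(t/T_0)U(t)u_0+\cI B(u,u)
\]
is a contraction on a ball of radius $C\ve T^\delta$ in $Z_{T_0}$. The fixed point depends smoothly on $u_0$ and commutes with translations, so it belongs to $C_tH^\infty$ if $u_0\in H^\infty$. By uniqueness \cite{KM2,CCR}, it is the smooth solution of \eqref{NV} for $|t|\le2T_0$.

Suppose that $\|v(nT_0)\|_{H^s}\le\ve T^\delta$ for $0\le n\le n_0$, where $n_0T_0\le T$. Then $v$ extends to $[0,(n_0+1)T_0]$. We glue the $O(T/T_0)$ fixed points with a smooth partition of unity at scale $T_0$. Since $\|u\|_{Z_T}\le(T/T_0)\|u\|_{Z_{T_0}}$, this gives an extension with
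\[
\|\tilde v\|_{Z_T}\lesssim(T/T_0)^2\,\ve T^\delta=\ve T^{17\delta}.
\]
Proposition \ref{Apriori} yields \eqref{growth} on $[0,(n_0+1)T_0]$. In particular $\|v((n_0+1)T_0)\|_{H^s}\le C\ve T^{\delta/2}\le\ve T^\delta$. By induction, the solution exists beyond time $T$ and satisfies \eqref{growth}.

A general $v_0\in H^s$ is the limit of smooth data of no larger norm. Their solutions are uniformly bounded on $[0,T]$, so finitely many applications of \cite[Theorem 1.1]{CCR} give the result for $v_0$. \qed

\medskip
The last assertion of Corollary \ref{CorE} follows from the same construction, carried out in $L^2$. Indeed, since $\jb{\xi_3}^s\lesssim\jb{\xi_1}^s+\jb{\xi_2}^s$ for $s>0$, the $H^s$ norm grows at most by a constant factor on each interval of length $T_0$.

\section{Blow up in finite time}\label{S6}

We now prove the second part of Theorem \ref{Main}. The notation of this section is independent of the previous ones.

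\subsection{A family of explicit solutions}
For $f\in C^\infty(\R/2\pi\mathbb Z)$, let $a_n=a_n(t,z)$ be the Fourier coefficients of
\[
G(\theta)=f(\theta)\exp\big(i(x\cos\theta+y\sin\theta-2t\cos3\theta)\big),
\]
and define
\[
\psi=a_0,\qquad Q[f]=\tfrac12|a_0|^2+\sum_{n\ge1}|a_n|^2 .
\]
Thus $Q$ is a quadratic form with $0\le Q[f]\le\|f\|^2$, where $\|\cdot\|$ is the norm of $L^2(d\theta/2\pi)$. We have
\be\label{an}
\pd_za_n=\tfrac i2a_{n+1},\qquad\pd_{\bar z}a_n=\tfrac i2a_{n-1},\qquad\pd_ta_n=-i(a_{n+3}+a_{n-3}).
\ee
In particular $\Delta\psi+\psi=0$. The series for the derivatives of $Q$ telescope, and give
\be\label{dQ}
\pd_xQ=-\ima(\bar\psi\psi_y),\qquad\pd_yQ=\ima(\bar\psi\psi_x),\qquad\Delta Q=2\ima(\bar\psi_y\psi_x).
\ee
By van der Corput's lemma, $\psi$ and its derivatives are $O(\jb z^{-1/2})$, locally uniformly in $t$. The same is true of the angular derivative of $\psi$, which is a function of the same form. Writing the last expression in \eqref{dQ} in polar coordinates, we find, for all spatial derivatives $\pd^\al$,
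\be\label{decay}
\pd^\al\nabla_{t,x,y}Q=O(\jb z^{-1}),\qquad\pd^\al\Delta Q=O(\jb z^{-2}).
\ee
At $t=0$ the constants are $O_\al(\|f\|_{C^2}^2)$.

The next lemma is the double Moutard transformation of the zero solution (see \cite{TT,NTT}). We verify it in the present normalization.

\begin{lem}\label{Mout}
Let $\eta\in\R$ and $\tau=Q[f]-\eta$. On any compact time interval on which $\inf\tau>0$, the function $v=-2\Delta\ln\tau$ belongs to $C_tH^\infty$ and solves \eqref{NV}, with $w=24\pd_z^2\ln\tau$.
\end{lem}

\begin{proof}
Put $[j,k]=\frac12(\pd_z^j\psi\,\pd_z^k\bar\psi-\pd_z^j\bar\psi\,\pd_z^k\psi)$, where $\pd_z^{-1}$ stands for $-4\pd_{\bar z}$. From \eqref{an} we get $\tau_t=\tau_++\overline{\tau_+}$ with $\tau_+=8([0,3]-2[1,2])$, and
\begin{gather*}
\tau_z=[0,1],\qquad\tau_{zz}=[0,2],\qquad\tau_{zzz}=[0,3]+[1,2],\qquad\pd_{\bar z}\tau_+=2([0,2]-[-1,3]),\\
-4\tau_{\bar z}=[-1,0],\qquad-4\tau_{z\bar z}=[-1,1],\\
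-4\tau_{zz\bar z}=[-1,2]+[0,1],\qquad-4\tau_{zzz\bar z}=[-1,3]+2[0,2].
\end{gather*}
It follows that
\[
\tau\pd_{\bar z}\tau_+-\tau_+\tau_{\bar z}=8\big(\tau\tau_{zzz\bar z}-3\tau_z\tau_{zz\bar z}+3\tau_{zz}\tau_{z\bar z}-\tau_{zzz}\tau_{\bar z}\big)+6(\tau\tau_{zz}-\tau_z^2).
\]
Indeed, the coefficients of $\tau$ agree, and what remains is the Pl\"ucker relation
\[
[-1,0][1,2]-[-1,1][0,2]+[-1,2][0,1]=0 .
\]
With $F=\ln\tau$, division by $\tau^2$ gives
\[
\pd_{\bar z}(\tau_+/\tau)=8F_{zzz\bar z}+48F_{zz}F_{z\bar z}+6F_{zz}.
\]
We apply $-8\pd_z$ and add the complex conjugate. Since $v=-8F_{z\bar z}$ and $w=24F_{zz}$, the result is \eqref{NV}. By \eqref{decay}, $v$ and its derivatives are $O(\jb z^{-2})$, so $v\in C_tH^\infty$. Finally $w=O(\jb z^{-1})$ and $\pd_{\bar z}w=-3\pd_zv$, so $w=-3\pd_{\bar z}^{-1}\pd_zv$ by Liouville's theorem.
\end{proof}

We shall need two facts on the sesquilinear form $Q[f,\tilde f]$ associated with $Q$. First,
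\be\label{L2}
\|\Delta Q[f,\tilde f]\|_{L^2(\R^2)}\lesssim\|f\|\,\|\tilde f\| .
\ee
This is Plancherel's identity: by \eqref{dQ} the symbol is a multiple of $\sin(\theta-\theta')$, and the map $(\theta,\theta')\mapsto e^{i\theta}-e^{i\theta'}$ is two-to-one with Jacobian $|\sin(\theta-\theta')|$. Second, if $f$ and $\tilde f$ have disjoint supports, the kernel of the conjugate function gives
\be\label{cot}
|Q[f,\tilde f]|\lesssim\iint\Big|f(\theta)\tilde f(\theta')\cot\frac{\theta-\theta'}2\Big|\,d\theta\,d\theta' .
\ee

\subsection{Gaussian beams}
Let $b$ be a large parameter and $\ell=\ln b$. Let $f_0=C_be^{b\cos\theta}$, normalized by $\|f_0\|=1$, so that $\|f_0\|_{L^1}\sim b^{-1/4}$. The corresponding wave is a Gaussian beam with a complex center, as in \cite{De}. Put
\[
\omega(x)=\Big(\frac{x^2+b^2}b\Big)^{1/2},\qquad Y=\frac y{\omega(x)},\qquad\Phi(Y)=\frac1{\sqrt\pi}\int_{-\infty}^Ye^{-u^2}du .
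\]
We write $\approx$ for equality up to a factor $1+O(\ell^2/b)$.

\begin{lem}\label{Beam}
Let $f=f_0$ and $t=0$, and let $K$ be a large absolute constant. For $|Y|\le2K\sqrt\ell$,
\[
|\psi|^2\approx\frac{\Phi'(Y)}\omega,\qquad\Delta Q\approx\frac{\Phi''(Y)}{\omega^2},\qquad\nabla\psi=i\psi\,\big((1,0)+O(\sqrt{\ell/b})\big).
\]
For $|Y|\ge\frac12K\sqrt\ell$ we have $|\psi|+|\nabla\psi|\lesssim b^{-100}\jb z^{-1/2}$. On the whole plane, $Q=\Phi(Y)+O(\ell^2/b)$.
\end{lem}

\begin{proof}
We have $\psi=C_bJ_0(r)$, where $r^2=(x-ib)^2+y^2$ and $C_b^{-2}=I_0(2b)\approx e^{2b}(4\pi b)^{-1/2}$. Choose the root with $\ima r=-b\cos\vartheta\le0$. Then $y^2=x^2\tan^2\vartheta+b^2\sin^2\vartheta$ when $\cos\vartheta\neq0$, so in all cases
\[
\sin^2\vartheta\le Y^2/b\le\tan^2\vartheta .
\]
For $|Y|\le2K\sqrt\ell$ this gives $2b(1-\cos\vartheta)=Y^2+O(\ell^2/b)$, and $r\approx x-ib$. The asymptotics of Bessel functions give $|J_0(r)|^2\approx e^{2|\ima r|}/(2\pi|r|)$ and $J_0'(r)\approx iJ_0(r)$. The first three assertions follow, because
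\[
\nabla\psi=C_b\frac{J_0'(r)}r\,(x-ib,\,y),\qquad\Delta Q=-2by\,C_b^2\,\Big|\frac{J_0'(r)}r\Big|^2 .
\]
For $|Y|\ge\frac12K\sqrt\ell$ we have $b-|\ima r|\ge K^2\ell/10$. The next assertion then follows from $\jb r\gtrsim\jb z/b$ and $|J_0(r)|+\jb r|J_0'(r)/r|\lesssim\jb r^{-1/2}e^{|\ima r|}$.

On the axis $y=0$ the function $G$ is even, so $Q=\frac12$. For $|Y|\le2K\sqrt\ell$ we integrate $\pd_yQ\approx\Phi'(Y)/\omega$ from the axis. Any other point is joined to this region by an arc of a circle centered at the origin, along which $|\nabla Q|\lesssim b^{-200}\jb z^{-1}$.
\end{proof}

\subsection{Size of the initial datum}
Put
\[
\eta=b^{-1/2},\qquad\nu=2K\sqrt{\ell/b},\qquad\tau=Q[f_1+f_2+f_3]-\eta,
\]
where
\[
f_1(\theta)=f_0(\theta+\nu),\qquad f_2(\theta)=f_0(\theta-\pi-\nu),\qquad f_3(\theta)=\sqrt{2\eta}\,f_0(\theta-\tfrac\pi2)\,e^{-2ib\cos\theta}.
\]
The first two beams are almost opposite and cross at the origin. The third one is weak and vertical, with center $(2b,0)$.

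\begin{prop}\label{Size}
At $t=0$ we have $\tau\ge\frac34\eta$, and $v_0=-2\Delta\ln\tau$ satisfies $\|v_0\|_{H^k}\lesssim_k\ell^{3/4}b^{-1/4}$ for every $k$.
\end{prop}

\begin{proof}
Let $\psi_j$ be the wave associated with $f_j$, and $Q_{jk}=Q[f_j,f_k]$. After a rotation and a translation, Lemma \ref{Beam} applies to each beam, with $Y$ replaced by
\[
Y_1=\frac{x\sin\nu+y\cos\nu}{\omega(x)},\qquad Y_2=\frac{x\sin\nu-y\cos\nu}{\omega(x)},\qquad Y_3=\frac{2b-x}{\omega(y)} .
\]
For $j=1,2$ we have evaluated $\omega$ at $x$ instead of the rotated coordinate. In the region $|Y_j|\lesssim\sqrt\ell$ this changes $\omega$ by a factor $1+O(\nu^2)$, which is within the errors of the lemma. Let $\Phi_j=\Phi(Y_j)$ and $\Sigma_j=\{|Y_j|\le K\sqrt\ell\}$.

\medskip\noindent
{\bf Step 1. Positivity.}
Each $f_j$ is exponentially small outside a small fixed arc, so \eqref{cot} gives $Q_{12}=O(\nu b^{-1/2})$ and $Q_{13},Q_{23}=O(b^{-3/4})$. Therefore
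\[
\tau=-\eta+\Phi_1+\Phi_2+2\eta\Phi_3+O(b^{-3/4}).
\]
In the wedge $\mathcal W=\{Y_1<0,\ Y_2<0\}=\{|y|<-x\tan\nu\}$ we have $Y_3\ge\sqrt b$. Outside $\mathcal W$ we have $\Phi_1+\Phi_2\ge\frac12$. Hence, on the whole plane,
\be\label{tau0}
\tau=\tau_0\big(1+O(b^{-1/4})\big),\qquad\tau_0:=\eta+\Phi_1+\Phi_2 .
\ee

\medskip\noindent
{\bf Step 2. Removal of the error terms.}
We have $-v_0/2=\Delta\tau/\tau-|\nabla\tau|^2/\tau^2$. Outside $\Sigma_j\cap\Sigma_k$, Lemma \ref{Beam}, \eqref{dQ} and \eqref{decay} give
\[
|\nabla Q_{jk}|\lesssim\min\{b^{-100},b^5\jb z^{-1}\},\qquad|\Delta Q_{jk}|\lesssim\min\{b^{-100},b^5\jb z^{-2}\}.
\]
These functions are $O(b^{-40})$ in $L^4$ and in $L^2$ respectively, and we may discard them.

The set $\Sigma_3$ does not meet $\mathcal W$, so $\tau\gtrsim1$ on it. By \eqref{L2}, the terms $\Delta Q_{j3}/\tau$ are $O(\eta^{1/2})=O(b^{-1/4})$ in $L^2$. Since $\int\omega^{-3}dx\sim b^{-1/2}$, the terms $\nabla Q_{j3}/\tau$ are $O(\eta^{1/2}b^{-1/8})$ in $L^4$.

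For $j=1,2$, let $\Phi_j'$ and $\Phi_j''$ denote $\Phi'(Y_j)$ and $\Phi''(Y_j)$ on $\Sigma_j$, and zero elsewhere. Then
\be\label{Phi}
\Phi_j'\lesssim\sqrt\ell\,\Phi_j,\qquad|\Phi_j''|\lesssim\sqrt\ell\,\Phi_j',\qquad|\Phi_j\Phi_j''-\Phi_j'^2|\lesssim\Phi_j^2\,\mathbf 1_{\Sigma_j},
\ee
the last bound because $(\ln\Phi)''$ is bounded. In particular, $|\psi_j|^2/\tau$ is $O(\ell^Cb^{-1/8})$ in $L^4$, and $\Delta Q_{jj}/\tau$ is $O(\ell^Cb^{-1/4})$ in $L^2$. Relative errors of size $b^{-1/4}$ in these terms are thus harmless. Finally, $\nabla\psi_j=i\psi_j((\pm1,0)+O(\nu))$ on $\Sigma_j$, with opposite signs for $j=1,2$. By \eqref{dQ},
\[
\nabla Q_{jj}=|\psi_j|^2\big((0,\pm1)+O(\nu)\big)\ \text{ on }\Sigma_j,\qquad|\nabla Q_{12}|+|\Delta Q_{12}|\lesssim\nu|\psi_1\psi_2|\ \text{ on }\Sigma_1\cap\Sigma_2 .
\]
Up to an error $O(b^{-1/4})$ in $L^2$, we conclude that
\be\label{vmain}
-\frac{v_0}2=\frac{\tau_0(\Phi_1''+\Phi_2'')-(\Phi_1'-\Phi_2')^2}{\omega^2\tau_0^2}+O\Big(\frac{\nu\sqrt{\Phi_1'\Phi_2'}}{\omega\,\tau_0}\Big).
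\ee

\medskip\noindent
{\bf Step 3. The main terms.}
Put $H_1=\Phi_1'(\eta+\Phi_2)\tau_0^{-2}$ and $H_2=\Phi_2'(\eta+\Phi_1)\tau_0^{-2}$. The numerator in \eqref{vmain} equals
\[
\sum_{j=1,2}(\Phi_j\Phi_j''-\Phi_j'^2)+\Phi_1''(\eta+\Phi_2)+\Phi_2''(\eta+\Phi_1)+2\Phi_1'\Phi_2' .
\]
By \eqref{Phi}, the square of the right-hand side of \eqref{vmain} is therefore
\[
\lesssim\omega^{-4}\big(\mathbf 1_{\Sigma_1\cup\Sigma_2}+\ell H_1^2+\ell H_2^2\big)+\nu^2\sqrt\ell\,\omega^{-2}H_1\mathbf 1_{\Sigma_1\cap\Sigma_2},
\]
and $H_j\lesssim\sqrt\ell$. Since $\Phi_1$ increases and $\Phi_2$ decreases in $y$, we have $H_1\lesssim\omega\,\pd_y(\Phi_1/\tau_0)$. Hence $\int H_1\,dy\lesssim\omega$, and the same holds for $H_2$. On $\Sigma_1\cap\Sigma_2$ we have $|x|\sin\nu\le K\sqrt\ell\,\omega(x)$, which forces $|x|\le b$. Integrating first in $y$, we obtain
\[
\|v_0\|_{L^2}^2\lesssim b^{-1/2}+\ell^{3/2}\int_\R\frac{dx}{\omega^3}+\nu^2\sqrt\ell\int_{-b}^b\frac{dx}\omega\lesssim\ell^{3/2}b^{-1/2}.
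\]

\medskip\noindent
{\bf Step 4. Higher derivatives.}
For $|\al|\ge1$, \eqref{dQ} gives $|\pd^\al\tau|\lesssim\|f_1+f_2+f_3\|_{L^1}^2\lesssim\eta\lesssim\tau$. In particular $\tau(z')\lesssim\jb{z-z'}\tau(z)$. The function $\tau^2v_0=2(|\nabla\tau|^2-\tau\Delta\tau)$ has spectrum in $|\xi|\le4$, so each of its derivatives is its convolution with a fixed Schwartz function. Consequently $\|\tau^{-2}\pd^\al(\tau^2v_0)\|_{L^2}\lesssim\|v_0\|_{L^2}$. The Leibniz rule gives $\|v_0\|_{H^k}\lesssim_k\|v_0\|_{L^2}$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}, part 2}
We first show that $\tau<0$ at $t=b$, $z=(16b,0)$. At this point the phase in $G$ is
\[
-2b\cos\theta+b\,(18\cos\theta-2\cos3\theta).
\]
The last bracket is $16+O(\theta^4)$ near $0$ and $-16+O((\theta-\pi)^4)$ near $\pi$. Since $Q^{1/2}$ is a seminorm bounded by $\|\cdot\|$, we get for $j=1,2$
\[
Q[f_j]^{1/2}\big|_{t=b,\,z=(16b,0)}\le Q[f_j]^{1/2}\big|_{t=0,\,z=(-2b,0)}+O(b\nu^4)\lesssim\ell\,b^{-1/2}.
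\]
Here we used Lemma \ref{Beam} and $Y_j(-2b,0)\le-K\sqrt\ell$.

For the third beam, the total phase of $G$ is $14b\cos\theta-2b\cos3\theta$, with derivative $-20b+O(b|\theta-\frac\pi2|)$. Therefore
\[
Q[f_3]\le(20b)^{-2}\sum_n(n+20b)^2|a_n|^2=(20b)^{-2}\|(\pd_\theta+20ib)G\|^2\lesssim\eta/b .
\]
Altogether $Q[f_1+f_2+f_3]\lesssim\ell^2/b\ll\eta$, so $\tau<0$ at this point.

By \eqref{decay} and Proposition \ref{Size}, there is a disc outside which $\tau\ge\eta/2$ for all $0\le t\le b$. Hence there is a first time $T^*\in(0,b)$ at which $\tau$ vanishes at some point of the disc. By Lemma \ref{Mout}, $v=-2\Delta\ln\tau$ is the smooth solution with datum $v_0$ on $[0,T^*)$.

Let $s'>-1$, and suppose that $\|v(t_n)\|_{H^{s'}}$ is bounded along a sequence $t_n\uparrow T^*$. Take $\phi\in C_0^\infty$ equal to one near the disc. Then $\Delta(\phi\ln\tau(t_n))$ is bounded in $H^{s'}$. The compactly supported functions $\phi\ln\tau(t_n)$ are therefore bounded in $H^{s'+2}\subset L^\infty$, which contradicts the vanishing of $\tau$. Thus $\|v(t)\|_{H^{s'}}\to\infty$ as $t\uparrow T^*$, and $T^*(v_0)=T^*<b$.

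Finally, given $s$ and a small $\ve$, take $b=C\ve^{-4}|\ln\ve|^3$ with $C=C(s)$ large. Proposition \ref{Size} gives $\|v_0\|_{H^s}\le\ve$. This completes the proof of Theorem \ref{Main}. \qed

\end{document}
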